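\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsbsy,mathrsfs}

\newcommand{\bS}{{\boldsymbol S}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\h}{{\mathscr H}}
\newcommand{\A}{{\mathscr A}}
\newcommand{\B}{{\mathscr B}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\I}{{\mathscr I}}
\newcommand{\J}{{\mathscr J}}
\newcommand{\LL}{{\mathscr L}}
\newcommand{\M}{{\mathscr M}}
\newcommand{\N}{{\mathscr N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\ee}{\boldsymbol{e}}
\newcommand{\dm}{\,d\boldsymbol{m}(\zeta)}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Pf}{{\bf Proof. }}
\newcommand{\bl}{\blacksquare}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
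\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Complemented subspaces of $\bS_p$]{Complemented subspaces of
Schatten--von Neumann classes $\bs{S_p}$ with $\bs{p<1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complemented subspaces of the Schatten--von Neumann class
$\bS_p$ for $0<p<1$: every infinite-dimensional one is isomorphic either to
$\ell^2$ or to $\bS_p$.

The proof rests on a description of all bounded operators on $\bS_p$. Each of
them is a norm limit of sums of three terms: an elementary operator, an
elementary operator composed with transposition, and an operator that factors
through Hilbert space.
\end{abstract}

\maketitle

\tableofcontents

\section{\bf Introduction}
\label{In}

The subject of this paper is the isomorphic structure of the Schatten--von
Neumann classes $\bS_p$ in the range $0<p<1$.

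Let $\h$ be the complex space $\ell^2$ with its standard basis
$\{\ee_j\}_{j\ge1}$. The class $\bS_p$ consists of the matrices $x$ of compact
operators on $\h$ whose singular values satisfy
$$
\|x\|_p\df\Big(\sum_{j\ge1}s_j(x)^p\Big)^{1/p}<\infty.
$$
For $p<1$ it is a {\it $p$-Banach space}: it is complete and
$\|x+y\|_p^p\le\|x\|_p^p+\|y\|_p^p$, see \cite{Mc}.

\medskip

{\bf Definition.} A subspace of a $p$-Banach space $X$ is {\it complemented}
if it is the range of a bounded linear projection on $X$. The space $X$ is
{\it primary} if, whenever $X\cong Y\oplus Z$, one of the spaces $Y$, $Z$ is
isomorphic to $X$.

\medskip

The problem of listing the complemented subspaces of $\bS_p$ up to isomorphism
goes back to Arazy and Lindenstrauss \cite{AL}, who worked in the Banach range.
For $1<p<\infty$, $p\ne2$, they found nine infinite-dimensional ones and asked
whether there are others. Schechtman \cite{Sch} raised the number to twelve.
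Arazy \cite{Ar} proved that $\bS_p$ is primary for these $p$. To our knowledge,
a complete list has not been obtained for any $p\ne2$.

For $p<1$, Stiles \cite{St} showed that every infinite-dimensional complemented
subspace of $\ell^p$ is isomorphic to $\ell^p$, and Kalton \cite{Ka} described
the operators on $L^p$. Operators on $\bS_p$ have recently been studied by
Huang, Sukochev and Yu \cite{HSY} in a setting that includes $p<1$. They proved
that the operators that preserve no copy of $\bS_p$ form an ideal (see Remark
5.19 there), and they examined when a copy of $\bS_p$ contains a complemented
copy.

We solve the classification problem for all $p<1$. The following is proved in
\S\,\ref{Compl}.

\medskip

{\bf Main result.} {\it Let $0<p<1$. Every infinite-dimensional complemented
subspace of $\bS_p$ is isomorphic to $\ell^2$ or to $\bS_p$.}

\medskip

In particular, $\bS_p$ is primary. Our method gives nothing for $p\ge1$, where
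the statement is false unless $p=2$.

There are two difficulties. One has to rule out all non-Hilbertian complemented
subspaces that are smaller than $\bS_p$. One also has to identify the large
ones without Pe\l czy\'nski's decomposition method, because $\bS_p$ is not
isomorphic to $\ell^p(\bS_p)$ when $p<1$. Both steps depend on a description of
the algebra $\B$ of bounded operators on $\bS_p$.

We write $\xi\otimes\eta$ for the matrix $\xi\eta^{\rm t}$, where
$\xi,\eta\in\h$. Let $\LL$ be the algebra of bounded operators on $\h$. For
$a,b\in\LL$ and $x\in\bS_p$, put
$$
(a\otimes b)x\df axb^{\rm t},\qquad \s x\df x^{\rm t}.
$$
Thus $(a\otimes b)(\xi\otimes\eta)=a\xi\otimes b\eta$ and
$\s(\xi\otimes\eta)=\eta\otimes\xi$.

\medskip

{\bf Definition.} An operator on $\bS_p$ is {\it elementary} if it is a finite
sum of operators $a\otimes b$. For $p$-Banach spaces $X$ and $Y$, let $\J(X,Y)$
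be the norm closure of the set of operators from $X$ to $Y$ that factor through
$\ell^2$. We put $\J\df\J(\bS_p,\bS_p)$; this is a closed two-sided ideal of
$\B$.

\medskip

After some inequalities in \S\,\ref{Ineq}, we prove in \S\,\ref{Appr} that the
operators $U_1+U_2\s$, with $U_1$ and $U_2$ elementary, are dense in $\B/\J$.
This is the central step. In \S\,\ref{Symb} we identify $\B/\J$ with a quotient
of a concrete algebra of symbols. We deduce in \S\,\ref{Fact} that the identity
of $\bS_p$ factors through every operator that preserves a non-Hilbertian
subspace. In \S\,\ref{Kth} we show that $K_0(\B/\J)=0$, which replaces the
decomposition method.

Several ideas come from earlier work. The decomposition in \S\,\ref{Appr} is an
analytic counterpart of the decomposition of matrices of multilinear forms of
bounded rank due to Efremenko, Garg, Oliveira and Wigderson \cite{EGOW}. In
Lemma \ref{upper} we compute an amplified norm by testing on rank one operators
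and passing to cyclic subspaces. This is the device by which Aleksandrov and
Peller \cite{AP} proved that Schur multipliers of $\bS_p$, $p\le1$, are
completely bounded; see \cite{Ma} for a related result on elementary operators
on the Calkin algebra. Section \ref{Kth} uses Eilenberg's swindle and the
linearization argument of Atiyah and Bott \cite{AB}.

\medskip

From now on $0<p<1$. For Hilbert spaces $\h_1$ and $\h_2$, let
$\bS_p(\h_1,\h_2)$ be the space of tensors $x=\sum s_j\,\xi_j\otimes\eta_j$,
where $\{\xi_j\}$ and $\{\eta_j\}$ are orthonormal, $s_j\ge0$ and
$\|x\|_p^p=\sum s_j^p<\infty$. This expansion shows that a bounded operator $T$
from $\bS_p(\h_1,\h_2)$ to a $p$-Banach space satisfies
\begin{equation}
\label{rank1}
\|T\|=\sup\big\{\|T(\xi\otimes\eta)\|:~\|\xi\|=\|\eta\|=1\big\}.
\end{equation}
Splitting the first factor as $\h\oplus\h$ or as $\h\oplus\C$, we obtain
\begin{equation}
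\label{square}
\bS_p\cong\bS_p\oplus\bS_p\cong\bS_p\oplus\ell^2.
\end{equation}
The orthogonal projection onto the span of $\ee_1,\dots,\ee_n$ is denoted by
$P_n$. We put $P^\perp=I-P$ and
$$
\Pi_nx\df P_n^\perp xP_n^\perp,\qquad x\in\bS_p.
$$
The operator norm of a matrix $x$ is $\|x\|$, and $\bs m$ is normalized
Lebesgue measure on the unit circle $\T$. We write $\dist(x,Y)$ for
$\inf_{y\in Y}\|x-y\|$. A $p$-Banach algebra is a $p$-Banach space with a
submultiplicative product. In a unital one, the Neumann series shows that the
invertible elements form an open set on which inversion is continuous.

\section{\bf Inequalities in $\bs{S_p}$ and the ideal $\J$}
\label{Ineq}

This section contains three inequalities and a formula for the distance to
$\J$. We use H\"older's inequality for the classes $\bS_r$, $0<r\le\infty$, and
{\it Weyl's lemma}: if $\{t_j\}$ and $\{s_j\}$ are nonincreasing nonnegative
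sequences with $t_1\cdots t_j\le s_1\cdots s_j$ for all $j$, then
$\sum t_j^p\le\sum s_j^p$. See \cite{GK}, Ch.~II, and \cite{Mc}.

\begin{lem}
\label{corner}
Let $Q_1,\dots,Q_m$ be orthogonal projections with mutually orthogonal ranges.
Then $\sum_k\|Q_kxQ_k\|_p\le\|x\|_p$ for every $x\in\bS_p$.
\end{lem}

\Pf Let $\|x\|_p=1$ and let $x=w|x|$ be the polar decomposition. Then
$x=a|x|^{1-p}b$, where $a=w|x|^{p/2}$ and $b=|x|^{p/2}$. The three factors have
norm one in $\bS_2$, $\bS_{p/(1-p)}$ and $\bS_2$. By the H\"older and
Cauchy--Schwarz inequalities,
$$
\sum_k\|Q_kxQ_k\|_p\le\sum_k\|Q_ka\|_2\|bQ_k\|_2\le1.\quad\bl
$$

\begin{lem}
\label{schur}
Let $x=\begin{pmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{pmatrix}\in\bS_p$, where
$x_{11}$ is an invertible $k\times k$ block, and let
$g=x_{22}-x_{21}x_{11}^{-1}x_{12}$. If $\|g\|\le s_k(x_{11})$, then
$$
\|x_{11}\|_p^p+\|g\|_p^p\le\|x\|_p^p.
$$
\end{lem}

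\Pf By assumption, the sequence
$s_1(x_{11}),\dots,s_k(x_{11}),s_1(g),s_2(g),\dots$ is nonincreasing. Call it
$\{t_j\}$. By Weyl's lemma, it suffices to check that
$t_1\cdots t_j\le s_1(x)\cdots s_j(x)$. For $j\le k$ this holds because
compression does not increase singular values.

Let $j=k+m$. Choose isometries $u$ and $v$ defined on $\C^m$ such that
$|\det(u^*gv)|=s_1(g)\cdots s_m(g)$. By Schur's determinant formula,
$$
t_1\cdots t_j=|\det x_{11}|\cdot|\det(u^*gv)|
=\big|\det\big((I_k\oplus u)^*x(I_k\oplus v)\big)\big|
\le s_1(x)\cdots s_j(x).\quad\bl
$$

The next lemma is standard.

\begin{lem}
\label{subh}
Let $f$ be a $k\times k$ matrix function analytic near the disc $|z|\le r$.
Then $\|f(0)\|_p^p\le\int_\T\|f(r\zeta)\|_p^p\dm$.
\end{lem}

\Pf The function $\log\big(s_1(f)\cdots s_j(f)\big)=\log\|\wedge^jf\|$ is
subharmonic or identically $-\infty$. Hence Weyl's lemma applies to
$t_j=s_j(f(0))$ and $s_j=\exp\int_\T\log s_j(f(r\zeta))\dm$. Jensen's
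inequality finishes the proof. $\bl$

\medskip

For $T\in\B$, the sequence $\|\Pi_nT\|$ is nonincreasing. Put
$$
\|T\|_{\rm e}\df\lim_{n\to\infty}\|\Pi_nT\|.
$$

\begin{lem}
\label{ideal}
{\em(i)} If an operator in $\J(X,Y)$ is bounded below on a closed subspace $Z$
of $X$, then $Z$ is isomorphic to a closed subspace of $\ell^2$.

{\em(ii)} $I-\Pi_n$ factors through $\ell^2$, and
$\dist(T,\J)=\|T\|_{\rm e}$ for every $T\in\B$.
\end{lem}

\Pf (i) Approximate the operator by a product $DC$, where $C:X\to\ell^2$ and
$D:\ell^2\to Y$. If the approximation is close enough, then $DC$ is bounded
below on $Z$, and so is $C$.

(ii) The range of the projection $I-\Pi_n$ consists of matrices of rank at most
$2n$. On it the quasi-norms of $\bS_p$ and $\bS_2$ are equivalent. Hence
$I-\Pi_n$ factors through $\ell^2$ and $\dist(T,\J)\le\|T\|_{\rm e}$.

For the reverse inequality it is enough to show that $\|\Pi_nA\|\to0$ for every
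bounded $A:\ell^2\to\bS_p$. (Much more precise results on such operators can be
found in \cite{PR}.) Suppose that $\|\Pi_nA\|>c>0$ for all $n$. Since
$P_mxP_m\to x$ for $x\in\bS_p$, we can find integers $n_0<n_1<\cdots$ and unit
vectors $v_k$ such that $\|Q_k(Av_k)Q_k\|_p>c$, where
$Q_k=P_{n_k}-P_{n_{k-1}}$. Let $x=\sum_{j=1}^m\pm Av_j$ with independent random
signs. The $p$-triangle inequality gives
$\frac12(\|b+a\|_p+\|b-a\|_p)\ge2^{-1/p}\|a\|_p$. Therefore, by Lemma
\ref{corner},
$$
\|A\|\sqrt m\ge{\mathbb E}\|x\|_p\ge\sum_{k=1}^m{\mathbb E}\|Q_kxQ_k\|_p
\ge2^{-1/p}cm.
$$
This is false for large $m$. $\bl$

\section{\bf Approximation by elementary operators}
\label{Appr}

Here we describe all bounded operators on $\bS_p$.

\begin{thm}
\label{dense}
Every $T\in\B$ is a norm limit of operators $U_1+U_2\s+R$, where $U_1$ and
$U_2$ are elementary and $R$ factors through $\ell^2$.
\end{thm}

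We shall expand the bilinear map $T(\xi\otimes\eta)$ around a point at which
the $p$th power of its quasi-norm grows at most quadratically on average. The
operators $U_1$ and $U_2$ will appear in the second Taylor coefficient of a
Schur complement.

The point is supplied by the Hilbert space case of the Borwein--Preiss
variational principle (\cite{BP}; see also \cite{CLSW}, Ch.~1, \S\,4): {\it if
$G$ is a continuous real function on a Hilbert space and $G$ is bounded above,
then for some vector $w$ the function $v\mapsto G(v)-\|v-w\|^2$ attains its
supremum.}

\begin{lem}
\label{base}
Let $T\in\B$. There exist $\xi_0,\eta_0\in\h$ such that for all
$\xi,\eta\in\h$,
$$
\int_\T\big\|T\big((\xi_0+\zeta\xi)\otimes(\eta_0+\zeta\eta)\big)\big\|_p^p\dm
\le\|T(\xi_0\otimes\eta_0)\|_p^p+2\|\xi\|^2+2\|\eta\|^2.
$$
\end{lem}

\Pf For $v=(\xi,\eta)\in\h\oplus\h$, put $F(v)=\|T(\xi\otimes\eta)\|_p^p$. Then
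$F$ is continuous and $F(v)\le\|T\|^p\|v\|^{2p}$. Since $p<1$, the function
$F(v)-\|v\|^2$ is bounded above. Hence for some $w$ the function
$F(v)-\|v\|^2-\|v-w\|^2$ has a point of maximum $v_0=(\xi_0,\eta_0)$. Compare
its values at $v_0+\zeta v$ and at $v_0$, integrate in $\zeta$, and use the
identity $\int_\T\|u+\zeta v\|^2\dm=\|u\|^2+\|v\|^2$. $\bl$

\medskip

{\bf Proof of Theorem \ref{dense}.} Take $\xi_0$ and $\eta_0$ from Lemma
\ref{base}. Let
$$
y_0\df T(\xi_0\otimes\eta_0)=\sum_js_j\,\alpha_j\otimes\beta_j
$$
be the Schmidt expansion. There are isometries $u,v\in\LL$ with
$u\alpha_j=v\beta_j=\ee_{2j}$ for all $j$. The operator $(u\otimes v)T$
satisfies Lemma \ref{base} with the same $\xi_0$ and $\eta_0$, and
$T=(u^*\otimes v^*)(u\otimes v)T$. So we may assume that $y_0$ is a diagonal
matrix with nonnegative entries.

Fix $\e>0$. For $\delta>0$, let $E$ be the coordinate projection corresponding
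to the diagonal entries of $y_0$ that exceed $\delta$. It has finite rank. Fix
$\delta$ so small that $\|E^\perp y_0\|_p<\e$. Let
$D=\sum_jd_j\,\ee_j\otimes\ee_j$ (a finite sum) be the inverse of $y_0$ on
$E\h$, extended by zero.

\medskip

{\it The Schur complement.} Let $\|\xi\|\le1$ and $\|\eta\|\le1$. Put
$L_\xi=T(\xi\otimes\eta_0)$, $M_\eta=T(\xi_0\otimes\eta)$ and
$$
f(z)=T\big((\xi_0+z\xi)\otimes(\eta_0+z\eta)\big)
=y_0+z(L_\xi+M_\eta)+z^2\,T(\xi\otimes\eta).
$$
Write $f$ as a block matrix with respect to $E\h\oplus E^\perp\h$, and set
$$
g=f_{22}-f_{21}f_{11}^{-1}f_{12}.
$$
We extend $g$ by zero on $E\h$. If $E=0$, then $g=f$ and all terms with
$f_{11}$ are to be omitted.

We have $f_{12}(0)=0$, $f_{21}(0)=0$ and $g(0)=E^\perp y_0$. The singular
values of $f_{11}(0)$ exceed $\delta$, while $\|g(0)\|\le\delta$. The
coefficients of $f$ are bounded in $\bS_p$ uniformly in $\xi$ and $\eta$.
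Consequently, there are $\rho>0$ and $K>0$, {\it independent of $\xi$ and
$\eta$}, such that in the disc $|z|<\rho$ the function $g$ is analytic, $f(z)$
satisfies the hypotheses of Lemma \ref{schur}, and
\begin{equation}
\label{taylor}
\|g(z)\|_p\le\e,\qquad\|g(z)-g_0-zg_1-z^2g_2\|_p\le K|z|^3.
\end{equation}
Here $g_0=E^\perp y_0$, $g_1=E^\perp(L_\xi+M_\eta)E^\perp$ and
\begin{equation}
\label{g2}
g_2=g_2(\xi,\eta)=E^\perp\big(T(\xi\otimes\eta)
-(L_\xi+M_\eta)D(L_\xi+M_\eta)\big)E^\perp.
\end{equation}
Fix $r\in(0,\rho)$ with $Kr\le\e^{1-p}$. Then fix $n$ such that $P_n\ge E$ and
$\|P_n^\perp y_0\|_p^p\le r^2$. Neither $r$ nor $n$ depends on $\xi$ and
$\eta$.

\medskip

{\it The estimate of $\Pi_ng_2$.} Apply Lemma \ref{schur} to $f(r\zeta)$, Lemma
\ref{base} to $r\xi$ and $r\eta$, and Lemma \ref{subh} to $f_{11}$. We obtain
$$
\int_\T\|g(r\zeta)\|_p^p\dm\le\|y_0\|_p^p+4r^2-\|Ey_0\|_p^p
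=\|E^\perp y_0\|_p^p+4r^2.
$$
Lemma \ref{subh} applied to $P_ngP_n$ gives
$$
\int_\T\|P_ng(r\zeta)P_n\|_p^p\dm\ge\|P_nE^\perp y_0\|_p^p
\ge\|E^\perp y_0\|_p^p-r^2.
$$
If $0\le s\le t\le\e$, then $t-s\le p^{-1}\e^{1-p}(t^p-s^p)$. Hence Lemma
\ref{corner} and \eqref{taylor} yield the pointwise estimate
$$
\|\Pi_ng\|_p\le\|g\|_p-\|P_ngP_n\|_p
\le p^{-1}\e^{1-p}\big(\|g\|_p^p-\|P_ngP_n\|_p^p\big).
$$
The last three inequalities imply that
$$
\int_\T\|\Pi_ng(r\zeta)\|_p\dm\le5p^{-1}\e^{1-p}r^2.
$$
Put $\gamma(z)=\Pi_n(g_0+zg_1+z^2g_2)$. By Jensen's inequality, \eqref{taylor}
and the choice of $r$,
$$
\int_\T\|\gamma(r\zeta)\|_p^p\dm\le\big((5/p)^p+1\big)\big(\e^{1-p}r^2\big)^p.
$$
With $\omega=e^{2\pi{\rm i}/3}$ we have
$3z^2\Pi_ng_2=\sum_{k=0}^2\omega^k\gamma(\omega^kz)$. Apply the $p$-triangle
inequality and integrate over the circle $|z|=r$. The powers of $r$ cancel, and
we get
\begin{equation}
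\label{small}
\|\Pi_ng_2(\xi,\eta)\|_p\le c_p\,\e^{1-p},
\qquad\|\xi\|\le1,\quad\|\eta\|\le1,
\end{equation}
where $c_p$ depends only on $p$.

\medskip

{\it The elementary operators.} We have
$$
L_\xi DM_\eta=\sum_jd_j\,(L_\xi\ee_j)\otimes(M_\eta^{\rm t}\ee_j),\qquad
M_\eta DL_\xi=\sum_jd_j\,(M_\eta\ee_j)\otimes(L_\xi^{\rm t}\ee_j).
$$
Each vector in parentheses is a bounded linear function of $\xi$ or of $\eta$.
So there are elementary operators $U_1$ and $U_2$ such that
$L_\xi DM_\eta=U_1(\xi\otimes\eta)$ and
$M_\eta DL_\xi=U_2\s(\xi\otimes\eta)$ for all $\xi$ and $\eta$. Put
$U=U_1+U_2\s$. Since $P_n^\perp\le E^\perp$, formula \eqref{g2} shows that
$$
\Pi_n(T-U)(\xi\otimes\eta)
=\tfrac12\,\Pi_n\big(g_2(\xi,\eta)-g_2(\xi,-\eta)\big).
$$
By \eqref{small} and \eqref{rank1}, $\|\Pi_n(T-U)\|\le2^{1/p}c_p\,\e^{1-p}$.
The operator $R=(I-\Pi_n)(T-U)$ factors through $\ell^2$, and
$T-U-R=\Pi_n(T-U)$. Since $\e$ is arbitrary, the theorem follows. $\bl$

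\section{\bf The algebra of symbols}
\label{Symb}

The aim of this section is to turn Theorem \ref{dense} into an exact
description of $\B/\J$.

\medskip

{\bf Definition.} Let $\A_0$ be the algebra of formal sums $u=u_1+u_2\s$, where
$u_1$ and $u_2$ lie in the algebraic tensor product $\LL\otimes\LL$, with the
relations $\s^2=1$ and $\s(a\otimes b)=(b\otimes a)\s$. Let $\I_0$ be the ideal
spanned by the elements $a\otimes b$ and $(a\otimes b)\s$ in which at least one
of $a$, $b$ has finite rank.

\medskip

Let $\h^\infty=\h\oplus\h\oplus\cdots$ and $a^\infty=a\oplus a\oplus\cdots$.
The algebra $\A_0$ acts on
$$
\M\df\bS_p(\h^\infty,\h^\infty):
$$
the element $a\otimes b$ acts as $a^\infty\otimes b^\infty$, and $\s$
interchanges the two factors. For $u_1\in\LL\otimes\LL$, let $\|u_1\|_{\rm cb}$
be its norm as an operator on $\M$. Since $\s$ is an isometry of $\M$, the
formula
$$
\|u_1+u_2\s\|^p\df\|u_1\|_{\rm cb}^p+\|u_2\|_{\rm cb}^p
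$$
defines a submultiplicative $p$-norm on $\A_0$. Let $\A$ be the completion of
$\A_0$, and let $\I$ be the closure of $\I_0$ in $\A$.

The action on $\M$ is contractive, so it extends to $\A$. Its restriction to
the corner $\bS_p$ of $\M$ is a contractive homomorphism $\pi:\A\to\B$, which
sends $a\otimes b$ and $\s$ to the operators so denoted in \S\,\ref{In}. If $a$
or $b$ has finite rank, then the range of $\pi(a\otimes b)$ consists of
matrices of bounded rank, and so this operator factors through $\ell^2$. Thus
$\pi(\I)\subset\J$.

\begin{thm}
\label{iso}
The homomorphism $\pi$ induces an isomorphism of $\A/\I$ onto $\B/\J$.
\end{thm}

We need some notation. For a state $\f$ on $\LL$, let $\h_\f$ be its GNS space
and let $a_\f$ be the image of $a\in\LL$ in $\h_\f$, so that
$(a_\f,c_\f)=\f(c^*a)$. For states $\f$, $\psi$ and
\begin{equation}
\label{u}
u=\sum_ia_i\otimes b_i+\sum_j(a_j'\otimes b_j')\s\in\A_0,
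\end{equation}
put
$$
\Phi_{\f,\psi}(u)\df\sum_i(a_i)_\f\otimes(b_i)_\psi\in\bS_p(\h_\f,\h_\psi).
$$
If finite families of vectors $\{\xi_i\}$ and $\{\eta_i\}$ have Gram matrices
$G=\{(\xi_k,\xi_i)\}_{i,k}$ and $H=\{(\eta_k,\eta_i)\}_{i,k}$, then polar
decomposition gives
\begin{equation}
\label{gram}
\Big\|\sum_i\xi_i\otimes\eta_i\Big\|_p=\big\|G^{1/2}(H^{1/2})^{\rm t}\big\|_p.
\end{equation}
In particular, $\|\Phi_{\f,\psi}(u)\|_p$ is a continuous function of the
finitely many numbers $\f(a_i^*a_k)$ and $\psi(b_i^*b_k)$.

A state on $\LL$ is {\it singular} if it vanishes on the compact operators. Put
$$
N(u)\df\sup\big\{\|\Phi_{\f,\psi}(u)\|_p:~\f\mbox{ and }\psi
\mbox{ are singular}\big\}.
$$
By {\it Glimm's lemma} (\cite{Di}, Lemma 11.2.1), a singular state is a
weak-star limit of vector states $a\mapsto(a\xi,\xi)$, $\|\xi\|=1$. The vectors
$\xi$ can be taken orthogonal to any given finite-dimensional subspace, since
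the state vanishes on the projection onto that subspace.

\begin{lem}
\label{upper}
If $u\in\A_0$, then $\dist(u,\I)^p\le N(u)^p+N(u\s)^p$.
\end{lem}

\Pf Let $u=u_1+u_2\s$ be given by \eqref{u}. The element
$q_n=P_n^\perp\otimes P_n^\perp$ commutes with $\s$, and $1-q_n\in\I_0$. Hence
$$
\dist(u,\I)^p\le\|uq_n\|^p=\|u_1q_n\|_{\rm cb}^p+\|u_2q_n\|_{\rm cb}^p.
$$
As $u\s=u_2+u_1\s$, it suffices to show that the nonincreasing sequence
$\|u_1q_n\|_{\rm cb}$ has limit at most $N(u)$.

By \eqref{rank1}, there are unit vectors $\xi_n$ and $\eta_n$ in the range of
$(P_n^\perp)^\infty$ such that
$$
\|u_1q_n\|_{\rm cb}-\frac1n
\le\Big\|\sum_ia_i^\infty\xi_n\otimes b_i^\infty\eta_n\Big\|_p
=\|\Phi_{\f_n,\psi_n}(u)\|_p.
$$
Here $\f_n(a)=(a^\infty\xi_n,\xi_n)$, $\psi_n(b)=(b^\infty\eta_n,\eta_n)$, and
the equality follows from \eqref{gram}. Let $(\f,\psi)$ be a weak-star cluster
point of the sequence $(\f_n,\psi_n)$. Both $\f$ and $\psi$ vanish on every
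$P_m$, so they are singular. By continuity,
$\lim\|u_1q_n\|_{\rm cb}\le\|\Phi_{\f,\psi}(u)\|_p\le N(u)$. $\bl$

\begin{lem}
\label{lower}
If $u\in\A_0$, then $N(u)\le\|\pi(u)\|_{\rm e}$.
\end{lem}

\Pf Let $u$ be given by \eqref{u}. Fix $n$ and singular states $\f$ and $\psi$.
By Glimm's lemma, there is a unit vector $\xi$ such that
$P_na_i\xi=P_nb_j'\xi=0$ for all $i,j$ and the numbers $(a_i^*a_k\xi,\xi)$ are
as close as we wish to $\f(a_i^*a_k)$. Next, there is a unit vector $\eta$ such
that $P_nb_i\eta=P_na_j'\eta=0$ and $a_j'\eta\perp a_i\xi$ for all $i,j$, and
the numbers $(b_i^*b_k\eta,\eta)$ are as close as we wish to $\psi(b_i^*b_k)$.
Then
$$
\Pi_n\pi(u)(\xi\otimes\eta)
=\sum_ia_i\xi\otimes b_i\eta+\sum_ja_j'\eta\otimes b_j'\xi.
$$
Left multiplication by the orthogonal projection onto the span of the vectors
$a_i\xi$ keeps the first sum and annihilates the second. So
$\|\Pi_n\pi(u)\|\ge\|\sum_ia_i\xi\otimes b_i\eta\|_p$. By \eqref{gram}, the
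right-hand side can be made arbitrarily close to $\|\Phi_{\f,\psi}(u)\|_p$.
$\bl$

\medskip

Lemma \ref{lower} shows that $N(u)\le\|u\|$. Hence for singular $\f$ and $\psi$
the maps $\Phi_{\f,\psi}$ extend to contractions on $\A$, and {\it both lemmas
hold for all $u\in\A$} by continuity.

\medskip

{\bf Proof of Theorem \ref{iso}.} We have
$\|\pi(u\s)\|_{\rm e}=\|\pi(u)\|_{\rm e}$. By Lemmas \ref{upper}, \ref{lower}
and \ref{ideal},
$$
\dist(u,\I)\le2^{1/p}\dist(\pi(u),\J),\qquad u\in\A.
$$
Thus the induced map is injective and has closed range. The range is dense by
Theorem \ref{dense}. $\bl$

\section{\bf Factorization of the identity}
\label{Fact}

We now show that every operator outside $\J$ generates $\B$ as an ideal.

\begin{thm}
\label{factor}
For $T\in\B$, the following conditions are equivalent:

{\em(i)} $T\notin\J$;

{\em(ii)} $ATB=I$ for some $A,B\in\B$;

{\em(iii)} $T$ is bounded below on a closed subspace that is not isomorphic to
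a Hilbert space.
\end{thm}

\Pf If (ii) holds, then $T$ is bounded below on $B\bS_p$. This space is
isomorphic to $\bS_p$, which contains $\ell^p$. So (ii) implies (iii). By Lemma
\ref{ideal}, (iii) implies (i).

Assume (i). By Theorem \ref{iso}, $T-\pi(u)\in\J$ for some
$u\in\A\setminus\I$. By Lemma \ref{upper}, after replacing $T$ and $u$ with
$T\s$ and $u\s$ if necessary, we have $\Phi_{\f,\psi}(u)\ne0$ for some singular
$\f$ and $\psi$. The tensors $c_\f\otimes d_\psi$ span a dense subspace of the
Hilbert tensor product, so we can choose $c,d\in\LL$ with
$(\Phi_{\f,\psi}(u),c_\f\otimes d_\psi)=1$.

Define a bounded functional on $\A$ by
$\lambda(v)=(\Phi_{\f,\psi}(v),I_\f\otimes I_\psi)$. Then
$\lambda((c^*\otimes d^*)u)=1$. Replacing $T$ and $u$ with
$(c^*\otimes d^*)T$ and $(c^*\otimes d^*)u$, we may assume that $\lambda(u)=1$.
Choose
$$
v=\sum_ia_i\otimes b_i+\sum_j(a_j'\otimes b_j')\s\in\A_0
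$$
with $\|u-v\|^p<\frac12$ and $\lambda(v)=\sum_i\f(a_i)\psi(b_i)=1$. By Lemma
\ref{ideal}, there is $n$ such that
\begin{equation}
\label{half}
\|\Pi_n(T-\pi(v))\|^p<\tfrac12.
\end{equation}

Let $\Sigma$ be the finite set that consists of $I$, the operators $a_i$,
$b_i$, $a_j'$, $b_j'$ and their adjoints. Fix $\e>0$. Using Glimm's lemma,
choose successively unit vectors $\xi_1,\eta_1,\xi_2,\eta_2,\dots$ in
$P_n^\perp\h$ such that
$$
|(a_i\xi_k,\xi_k)-\f(a_i)|<\e,\qquad|(b_i\eta_k,\eta_k)-\psi(b_i)|<\e,
$$
and each new vector is orthogonal to the images of all the earlier ones under
the operators in $\Sigma$. Define isometries $V$ and $W$ by $V\ee_k=\xi_k$ and
$W\ee_k=\eta_k$. Then $V^*a_j'W=0$, and the operators $V^*a_iV$ and $W^*b_iW$
are diagonal. Hence
$$
\|V^*a_iV-\f(a_i)I\|\le\e,\qquad\|W^*b_iW-\psi(b_i)I\|\le\e.
$$
Since $\s(V\otimes W)=(W\otimes V)\s$, we get
$$
(V^*\otimes W^*)\,\pi(v)\,(V\otimes W)=\sum_iV^*a_iV\otimes W^*b_iW.
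$$
For small $\e$, this operator differs from $I$ by an operator of norm less than
$2^{-1/p}$. Also $V^*\otimes W^*=(V^*\otimes W^*)\Pi_n$. Together with
\eqref{half} this gives
$$
\|(V^*\otimes W^*)\,T\,(V\otimes W)-I\|<1.
$$
So $(V^*\otimes W^*)T(V\otimes W)$ is invertible, and (ii) follows. $\bl$

\begin{cor}
The ideal $\J$ is the only maximal two-sided ideal of $\B$. An operator on
$\bS_p$ that is bounded below on a copy of $\ell^p$ is bounded below on a copy
of $\bS_p$.
\end{cor}

{\bf Remark.} Thus for $p<1$ the ideal considered in \cite{HSY} coincides with
$\J$. For $1\le p<\infty$, $p\ne2$, this fails: the projection onto the
diagonal matrices preserves a copy of $\ell^p$ but no copy of $\bS_p$.

\section{$\bs{K_0(\B/\J)=0}$}
\label{Kth}

This section provides our substitute for the decomposition method.

For a unital ring $R$, the group $K_0(R)$ is the Grothendieck group of the
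idempotent matrices over $R$ under direct sum. Here $e$ and $e'$ are identified
if $e=\alpha\beta$ and $e'=\beta\alpha$ for some rectangular matrices $\alpha$
and $\beta$ or, equivalently, if their ranges are isomorphic right $R$-modules.
We have $[e]=0$ if and only if $e\oplus1_m$ is equivalent to $1_m$ for some
$m\ge1$. See \cite{Bl}. Two idempotent matrices over $\B$ are equivalent if and
only if their ranges in finite powers of $\bS_p$ are isomorphic spaces. So we
may write $[X]\in K_0(\B)$ for any space $X$ isomorphic to such a range.

\begin{thm}
\label{K0}
$K_0(\B/\J)=0$.
\end{thm}

We shall show that every class lifts to $K_0(\A)$, and that $\pi$ annihilates
$K_0(\A)$.

\begin{lem}
\label{swindle}
The map $\pi_*:K_0(\A)\to K_0(\B)$ is zero.
\end{lem}

\Pf Put $\N=\bS_p(\h^\infty,\h)\oplus\bS_p(\h,\h^\infty)$, with $\s$
interchanging the summands. The natural identifications
$\h^\infty=\h\oplus\h^\infty$ and $\h^\infty=\h^\infty\oplus\h^\infty$ respect
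the action of $\LL$. They give topological isomorphisms of $\A$-modules
$$
\M\cong\bS_p\oplus\N\oplus\M,\qquad\N\cong\N\oplus\N.
$$
As spaces, $\M$ and $\N$ are isomorphic to $\bS_p$. For an idempotent
$e\in M_n(\A)$ we therefore have, in $K_0(\B)$,
$$
[e\M^n]=\pi_*[e]+[e\N^n]+[e\M^n],\qquad[e\N^n]=2[e\N^n].
$$
Hence $\pi_*[e]=0$. $\bl$

\medskip

Let $G_n$ be the group of invertible elements of $M_n(\A)$ that lie in
$1+M_n(\I)$.

\begin{lem}
\label{K1}
For every $g\in G_n$ there is $m$ such that $g\oplus1_m$ can be joined to $1$
by a path in $G_{n+m}$.
\end{lem}

\Pf Moving along a short segment, we may assume that $g\in1+M_n(\I_0)$. The
ideal $\I_0$ of $\A_0$ is generated by the idempotent $q=P_1\otimes I$. So
$g=1+\alpha\beta$, where $\alpha$ is an $n\times m$ matrix with entries in
$\A_0q$ and $\beta$ is an $m\times n$ matrix with entries in $q\A_0$. Put
$w=1+\beta\alpha$. Then
$$
\begin{pmatrix}1&-\alpha\\0&1\end{pmatrix}
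\begin{pmatrix}g&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\\beta&1\end{pmatrix}
=\begin{pmatrix}1&0\\\beta&1\end{pmatrix}
\begin{pmatrix}1&0\\0&w\end{pmatrix}
\begin{pmatrix}1&-\alpha\\0&1\end{pmatrix}.
$$
The triangular factors are joined to $1$ in $G_{n+m}$ by segments. Thus
$w\in G_m$, and it suffices to join $w$ to $1$ in $G_m$.

Let $\F$ be the ideal of $\A_0$ spanned by the elements $a\otimes b$ and
$(a\otimes b)\s$ in which {\it both} $a$ and $b$ have finite rank. We have
$$
q(a\otimes b)q=P_1aP_1\otimes b,\qquad
q(a\otimes b)\s q=(P_1a\otimes bP_1)\s\in\F.
$$
Hence $w=1+P_1\otimes b+k$, where now $b\in M_m(\LL)$ and $k\in M_m(q\F q)$.
Since $w$ commutes with $q1_m$, the operator $\pi(w)$ restricts to an
invertible operator on $(\ee_1\otimes\h)^m=\h^m$. This restriction equals
$I+b+c$, where $c$ has finite rank because $\pi(k)$ does.

The map $\iota(x)=1+P_1\otimes(x-I)$ is a continuous homomorphism from the
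group of invertible operators on $\h^m$, which is path connected, to $G_m$. So
$w$ can be joined to $\iota(I+b+c)^{-1}w$. This element has the form $1+k'$
with $k'\in M_m(\F)$, since $w-\iota(I+b+c)=k-P_1\otimes c$.

Finally, $k'$ lies in a finite-dimensional subalgebra. So $1+zk'$ is invertible
for all but finitely many $z\in\C$. Join $z=1$ to $z=0$ by a path that avoids
the exceptional points. $\bl$

\medskip

For Banach algebras, Lemma \ref{K1} and the six-term exact sequence would give
Lemma \ref{lift} below at once. As $\A$ is only a $p$-Banach algebra, we carry
out the classical argument (\cite{AB}, \cite{Bl}) in full. We start with the
known fact that Riesz idempotents exist in this setting.

\begin{lem}
\label{riesz}
Let $a$ be an element of a unital $p$-Banach algebra such that $\lambda-a$ is
invertible whenever $\re\lambda=\frac12$. Then there is an idempotent $e'$
commuting with $a$ such that $ae'+1-e'$ and $(1-a)(1-e')+e'$ are invertible.
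\end{lem}

\Pf Fix $t>2\|a\|+1$. Cover the segment
$\{\re\lambda=\frac12,~|\lambda|\le t\}$ by finitely many discs
$|\lambda-\lambda_j|<(4\|r_j\|)^{-1}$, $1\le j\le k$, where
$r_j=(\lambda_j-a)^{-1}$. The elements $x_0=a/t$ and $x_j=r_j/(2\|r_j\|)$
commute and have norm at most $\frac12$. Since
$\sum_{\nu\in\Z_+^{k+1}}2^{-p|\nu|}<\infty$, the map
$\{c_\nu\}\mapsto\sum c_\nu x^\nu$ is a continuous homomorphism on the
convolution algebra $\ell^1(\Z_+^{k+1})$.

Its image, with the quotient norm, is a commutative Banach algebra. There $a$
has norm at most $t$ and $r_j$ has norm at most $2\|r_j\|$. The identity
$\lambda-a=(\lambda_j-a)(1+(\lambda-\lambda_j)r_j)$ shows that the spectrum of
$a$ in this Banach algebra misses the line $\re\lambda=\frac12$. Take for $e'$
the Riesz idempotent of the part of the spectrum to the right of this line.
$\bl$

\begin{lem}
\label{lift}
The map $K_0(\A)\to K_0(\A/\I)$ is surjective.
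\end{lem}

\Pf Put $R=\A/\I$, and let a dot denote the image over $R$ of a matrix over
$\A$. Let $e\in M_n(R)$ be an idempotent and let $\dot x=e$. Then
$\exp(2\pi{\rm i}x)\in G_n$. By Lemma \ref{K1}, after bordering $e$ and $x$
with zeros, there is a path $\gamma:[0,1]\to G_n$ from $1$ to
$\exp(2\pi{\rm i}x)$. For $z=\exp(2\pi{\rm i}t)$, $0\le t\le1$, put
$$
\Lambda(z)=\exp(2\pi{\rm i}tx)\,\gamma(t)^{-1}.
$$
This is a continuous function on $\T$ with invertible values, and
$\Lambda(z)-(zx+1-x)\in M_n(\I)$.

The last difference can be approximated uniformly by trigonometric polynomials
with coefficients in $M_n(\I)$. Indeed, approximate it first by a function that
is piecewise linear in $t$. That function takes values in a finite-dimensional
space, where Fej\'er's theorem applies. Multiplying by a power of $z$, we
obtain a polynomial $Q$ over $M_n(\A)$ that is invertible on $\T$ and satisfies
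$$
\dot Q(z)=z^l(ze+1-e)\quad\mbox{for some }l\ge0.
$$

If $Q$ has degree $d\ge2$ and leading coefficient $q_d$, then
$$
\begin{pmatrix}1&-z^{d-1}q_d\\0&1\end{pmatrix}
\begin{pmatrix}Q&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\z&1\end{pmatrix}
=\begin{pmatrix}Q-z^dq_d&-z^{d-1}q_d\\z&1\end{pmatrix}
$$
has degree $d-1$. Repeat this step until the degree is at most one, and then
multiply by the inverse of the value at $z=1$. We get invertible $m\times m$
matrices $F_1$ and $F_2$ over the polynomial ring $\A[z]$ such that
\begin{equation}
\label{pencil}
F_1(Q\oplus1_{m-n})F_2=za+1-a,\qquad a\in M_m(\A).
\end{equation}
The right-hand side is invertible on $\T$. For $z\ne1$ it equals
$(1-z)(\lambda-a)$, where $\lambda=(1-z)^{-1}$ runs over the line
$\re\lambda=\frac12$. Let $e'\in M_m(\A)$ be the idempotent given by Lemma
\ref{riesz}.

By \eqref{pencil}, $z\dot a+1-\dot a$ has an inverse of the form
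$\sum_{|j|<k}c_jz^j$. Thus $\dot ac_{j-1}+(1-\dot a)c_j$ equals $0$ for $j\ne0$
and $1$ for $j=0$. The equations with $j\ne0$ give $\dot a^kc_0=0$ and
$(1-\dot a)^kc_{-1}=0$. The equation with $j=0$ then gives
$\dot a^k(1-\dot a)^k=0$.

We compute the cokernel of $z\dot a+1-\dot a$ on $R[z]^m$, as a right
$R$-module, in two ways. On the range of $1-\dot e'$, the matrix $1-\dot a$ is
invertible, and so $\dot a$ is nilpotent. Hence $z\dot a+1-\dot a$ is bijective
on $(1-\dot e')R[z]^m$. On the range of $\dot e'$, the leading coefficient
$\dot a$ is invertible. Division with remainder now shows that the cokernel is
isomorphic to $\dot e'R^m$.

On the other hand, by \eqref{pencil} it is isomorphic to the cokernel of
$\dot Q$ on $R[z]^n$, which is $R^{nl}\oplus eR^n$. Therefore
$[e]=[\dot e']-nl[1]$, and this class comes from $K_0(\A)$. $\bl$

\medskip

{\bf Proof of Theorem \ref{K0}.} By Lemma \ref{lift} and Theorem \ref{iso}, the
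composition $K_0(\A)\to K_0(\B)\to K_0(\B/\J)$ is surjective. By Lemma
\ref{swindle}, it is zero. $\bl$

\section{\bf Complemented subspaces of $\bs{S_p}$}
\label{Compl}

We are ready to prove the main result.

\begin{thm}
\label{main}
Let $0<p<1$ and let $X$ be the range of a bounded projection $\mathcal P$ on
$\bS_p$. If $\mathcal P\in\J$, then $X$ is finite-dimensional or isomorphic to
$\ell^2$. If $\mathcal P\notin\J$, then $X$ is isomorphic to $\bS_p$.
\end{thm}

\begin{lem}
\label{stable}
Let $X$ and $Y$ be $p$-Banach spaces. Suppose that bounded operators
$A:X\to Y$ and $B:Y\to X$ satisfy $I-BA\in\J(X,X)$ and $I-AB\in\J(Y,Y)$. Then
$X\oplus Z\cong Y\oplus\ell^2$ for some closed subspace $Z$ of $\ell^2$.
\end{lem}

\Pf Choose $C:X\to\ell^2$ and $D:\ell^2\to X$ with $\|I-BA-DC\|<1$. Put
$Y'=Y\oplus\ell^2$, and define $A':X\to Y'$ and $B':Y'\to X$ by $A'x=(Ax,Cx)$
and $B'(y,h)=By$. Since $BA+DC$ is invertible, $A'$ has a left inverse $L$.
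Then $Q=I-A'L$ is a projection, $QA'=0$ and $Y'\cong X\oplus QY'$.

We have $(I-A'B')(y,h)=((I-AB)y,\,h-CBy)$, so $I-A'B'\in\J(Y',Y')$. Hence
$Q=Q(I-A'B')\in\J(Y',Y')$. By Lemma \ref{ideal}, $QY'$ is isomorphic to a
closed subspace of $\ell^2$. $\bl$

\medskip

{\bf Proof of Theorem \ref{main}.} The first assertion follows from Lemma
\ref{ideal}, since $\mathcal P$ is the identity on $X$.

Let $\mathcal P\notin\J$. By Theorem \ref{factor}, the identity of $\bS_p$
factors through $X$. So $X\cong Y\oplus\bS_p$ for some $Y$, and \eqref{square}
gives
\begin{equation}
\label{absorb}
X\cong X\oplus\bS_p.
\end{equation}

By Theorem \ref{K0}, for some $m\ge1$ the idempotents
$\mathcal P'=\mathcal P\oplus1_m$ and $1_m$ are equivalent over $\B/\J$. Thus
there are operators $A_0:\bS_p^{\oplus(m+1)}\to\bS_p^{\oplus m}$ and
$B_0:\bS_p^{\oplus m}\to\bS_p^{\oplus(m+1)}$ such that $B_0A_0-\mathcal P'$ and
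$A_0B_0-I$ are matrices with entries in $\J$. The range of $\mathcal P'$ is
$X\oplus\bS_p^{\oplus m}$. Let $A$ be the restriction of $A_0$ to this range
and let $B=\mathcal P'B_0$. Modulo $\J$ we have
$\mathcal P'B_0A_0\equiv\mathcal P'$ and $AB\equiv(A_0B_0)^2\equiv I$. So Lemma
\ref{stable} applies and yields
$$
X\oplus\bS_p^{\oplus m}\oplus Z\cong\bS_p^{\oplus m}\oplus\ell^2.
$$
Since $\ell^2\oplus Z\cong\ell^2$, it follows from \eqref{square} that
$X\oplus\bS_p\cong\bS_p$. By \eqref{absorb}, $X\cong\bS_p$. $\bl$

\medskip

Both types occur, since the matrices supported in the first row form a
complemented copy of $\ell^2$. The next two statements follow from Theorem
\ref{main} because $\bS_p$ is not Hilbertian and $\ell^p$ is isomorphic to
neither $\ell^2$ nor $\bS_p$ (it contains no copy of $\ell^2$).

\begin{cor}
For $0<p<1$, the space $\bS_p$ is primary.
\end{cor}

\begin{cor}
\label{nolp}
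For $0<p<1$, the space $\bS_p$ has no complemented subspace isomorphic to
$\ell^p$. In particular, $\bS_p\not\cong\ell^p(\bS_p)$.
\end{cor}

{\bf Remark.} Corollary \ref{nolp} is much easier than Theorem \ref{main}, and
we do not claim it as new; compare the discussion of projections onto Hankel
matrices in \cite{Pe}, Ch.~6.

\medskip

Complex scalars were used in \S\,\ref{Appr} and, more seriously, in
\S\,\ref{Kth}. We leave the following question open.

\medskip

{\bf Problem.} Does Theorem \ref{main} hold for the space of real matrices of
class $\bS_p$?

\end{document}
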